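# ON THE GAUSSIAN APPROXIMATION OF OPTIMAL TESTS WITHOUT IDENTIFIABILITY, SMOOTHNESS OR DIMENSION RESTRICTIONS

Claude

*Autonomous unpublished manuscript*

Optimal tests under loss of identifiability are usually derived from a uniform quadratic expansion of the likelihood, which requires a parameter set of low complexity. We show that the underlying Gaussian approximation holds for every parameter set. If the log likelihood ratios of a model with respect to one fixed law are bounded by $\delta$, then every test based on $n$ independent observations has a counterpart in a Gaussian shift experiment, and conversely. The sample size, and the error probability at every parameter value, grow by at most a factor depending only on $\delta$. For small $\delta$ this factor is $1+O(\sqrt\delta+n^{-1/3})$. The same holds for the risk of any estimator of a real functional under convex loss, and for integrated convex losses. For tests, Lindeberg's condition can replace boundedness. We obtain optimal tests in semiparametric models whose nonidentifiable parameter has any dimension and whose parameter of interest need not be root-$n$ estimable. It also follows that density estimation and white noise have the same minimax rates for these problems on every class of densities bounded away from zero and infinity, including classes on which the two are not asymptotically equivalent.

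*AMS subject classifications.* Primary 62B15, 62G10; secondary 62C20, 62G20.

*Key words and phrases.* Asymptotic equivalence, comparison of experiments, exponential average test, interpolation, loss of identifiability, optimal test.

**1. Introduction.** Let $X_1,\dots,X_n$ be independent with common law $P_\theta$, $\theta\in\Theta$, and consider the hypotheses

$$H_0:\theta\in\Theta_0\quad\text{vs.}\quad H_1:\theta\in\Theta\setminus\Theta_0 .$$

When part of $\theta$ is not identifiable under $H_0$, there is usually no uniformly most powerful test, even asymptotically. Andrews and Ploberger (1994) found tests of greatest weighted average power for parametric models, and Song, Kosorok and Fine (2009) did so for semiparametric models. Both papers reduce the problem to one about the mean of a Gaussian process. In the semiparametric theory, the nonidentifiable parameter must range over a compact finite-dimensional set, the scores must form a Donsker class, and the parameter of interest must be root-$n$ estimable. We show that the reduction needs none of these conditions. Two examples indicate what they exclude.

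1.1. *Example 1: Subgroups in binary and current status regression.* A binary response $D$ has success probability $F_\theta(X)$ given covariates $X$. Under the alternative, $F_\theta$ changes on an unknown subgroup $\zeta$, which disappears under the null. In the change-point Cox model with current status data of Song, Kosorok and Fine (2009), $\zeta$ is a half-line. In change-plane analysis [Fan, Song and Lu (2017)] it is a half-space. If $\zeta$ ranges over half-spaces of growing dimension, or over unions of many strata, the Donsker condition is lost. The detectable alternatives may then lie much farther than $n^{-1/2}$ from the null.

1.2. *Example 2: Homogeneity in normal mixtures.* Consider testing a single normal law against a mixture when the mean and covariance are unknown. The separation between the components is not root-$n$ estimable. Song, Kosorok and Fine (2009, Section 6) left open the construction of optimal homogeneity tests with a nuisance parameter. The difficulty increases when the mixing distribution is unspecified or the dimension grows.

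1.3. *Description of main contribution.* There are two classical ways to replace an experiment by a Gaussian one. Local asymptotic normality [Le Cam (1986)] matches power functions at finitely many local alternatives at a time, or over compact sets of them. Likewise, the analyses of Dacunha-Castelle and Gassiat (1999) and Liu and Shao (2003) rely on Donsker conditions. Asymptotic equivalence [Brown and Low (1996), Nussbaum (1996)] matches all decision rules over infinite-dimensional sets, but it needs smoothness. For densities it holds above Hölder smoothness $1/2$ and fails at $1/2$ [Brown and Zhang (1998)]; see also Efromovich and Samarov (1996) and Ray and Schmidt-Hieber (2018). Beyond these limits, agreement between sampling and Gaussian models has been checked one problem at a time, as in Gerber, Han and Polyanskiy (2023).

We leave the parameter set arbitrary. Instead we restrict the decision problem and allow a change in sample size. This gives three results which, to our knowledge, are new.

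First, the two experiments have nearly the same set of power functions (Theorem 1). The bound holds in finite samples and involves no dimension, entropy or smoothness. It is multiplicative, so it remains informative at very small significance levels.

Second, the comparison extends to estimation of real functionals and to integrated losses such as $L_p$ loss (Theorem 2). Minimax rates therefore agree on every class of densities bounded away from zero and infinity. On equicontinuous classes the comparison holds with factors tending to one (Theorem 3). For these problems the smoothness threshold $1/2$ disappears.

Third, Lindeberg's condition alone gives a uniform Gaussian representation of all tests (Theorem 4). This yields optimal tests in both examples.

The proof interpolates between a Poisson sample and a Gaussian observation, as Guerra and Toninelli (2004) did for spin glasses. It smooths a minimum, as in Chernozhukov, Chetverikov and Kato (2013). Related arguments give universality of mutual information in low-rank models, with additive errors [Krzakala, Xu and Zdeborová (2016), Deshpande, Abbe and Montanari (2017)]. Kunisky (2024) proved universality results for tests of low coordinate degree. Closest in spirit is the "less noisy" order of channels, which compares Kullback–Leibler divergences under all priors [Makur and Polyanskiy (2018)].

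The new step is to apply the interpolation to a negative power mean of the posterior risks. This quantity is close to the Bayes risk, and it decreases at nearly the same rate under both kinds of observation. The derivative along the interpolation then has a sign, so no error accumulates. The passage from Bayes risks to risk functions is the standard duality of Le Cam (1986) and Torgersen (1991).

1.4. *Organization of paper.* Section 2 defines the experiments and lists the assumptions. Section 3 states the results, and Section 4 applies them to the examples. Section 5 discusses limitations. The proofs are in Section 6.

## 2. The experiments and assumptions.

2.1. *The two experiments.* The sample space is standard Borel, $\Theta$ is any set, and $P_0$ is a reference law. We write $P_0f=\int f\,dP_0$, and $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L_2(P_0)$. Put

$$u_\theta=dP_\theta/dP_0-1 .$$

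The sampling experiment $\mathcal P_n$ consists of $n$ independent observations from $P_\theta$. In the Gaussian experiment $\mathcal G_t$ one observes

$$Y(h)=\sqrt t\,\langle u_\theta,h\rangle+W(h),\qquad h\in L_2(P_0),$$

where $W$ is the centered Gaussian process with covariance $\langle h,h'\rangle$. The likelihood ratios with respect to $u=0$ are

$$\prod_{i=1}^n\{1+u_\theta(X_i)\}\qquad\text{and}\qquad \exp\{\sqrt t\,Y(u_\theta)-t\|u_\theta\|^2/2\}.$$

For $t'\ge t$, the experiment $\mathcal G_t$ can be generated from $\mathcal G_{t'}$ by rescaling and adding noise. Adding $v$ to the drift $\sqrt t\,u_\theta$ moves the law of $Y$ by at most $\|v\|$ in total variation.

2.2. *Matching statistics.* Statistics may be randomized. For experiments $\mathcal E=(P_\theta)$ and $\mathcal E'=(P'_\theta)$ and a number $\rho\ge1$, write $\mathcal E'\succeq_{k,\rho}\mathcal E$ if, for every statistic $S$ in $\mathcal E$ with values in $\{1,\dots,k\}$, there is a statistic $S'$ in $\mathcal E'$ with the same range such that

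$$(1)\qquad P'_\theta(S'=a)\le\rho\,P_\theta(S=a)\qquad\text{for all }\theta\in\Theta\text{ and }1\le a\le k.$$

This is a multiplicative form of $k$-deficiency [Torgersen (1991)]. It implies that the laws of $S$ and $S'$ are within $1-1/\rho$ in total variation, for every $\theta$. For $k=2$ it says that every test has a counterpart whose errors of both kinds are at most $\rho$ times as large, everywhere.

2.3. *The assumptions.* The finite-sample results use only the following condition.

**A** There is a $\delta>0$ such that $|\log(dP_\theta/dP_0)|\le\delta$ for all $\theta$.

In the asymptotic results, the sample space, $\Theta$ and all the laws may depend on $n$. Let $p_\theta$ and $p_0$ be densities with respect to a measure dominating $P_\theta$ and $P_0$.

**L** For some $\delta_n\to0$, the sets $E_\theta=\{|p_\theta-p_0|>\delta_np_0\}$ satisfy
$$\sup_\theta\ n\int_{E_\theta}(\sqrt{p_\theta}-\sqrt{p_0})^2\to0 .$$

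This is Lindeberg's condition, imposed uniformly in $\theta$. It does not require $n\int(\sqrt{p_\theta}-\sqrt{p_0})^2$ to be bounded. Under L, we define $\mathcal G_t$ with $u_\theta$ replaced by

$$\tilde u_\theta=v_\theta-P_0v_\theta,\qquad v_\theta=(p_\theta/p_0-1)1_{E_\theta^c}.$$

Suppose that $P_\theta\ll P_0$ and

$$(2)\qquad \sup_\theta\ nP_0\big[u_\theta^21\{|u_\theta|>\delta_n\}\big]\to0 .$$

Then L holds and $\sup_\theta\sqrt n\|u_\theta-\tilde u_\theta\|\to0$, so the truncation is immaterial.

The last assumption is used only to make the Gaussian optimal test explicit.

**N** $P_0$ is a null distribution. There is a closed subspace $\mathcal H$ of $L_2(P_0)$ such that the orthogonal projection $\Pi$ onto $\mathcal H^\perp$ satisfies $\sup_{\theta\in\Theta_0}\sqrt n\|\Pi\tilde u_\theta\|\to0$.

Typically $\mathcal H$ is the nuisance tangent space, and N plays the role of the no-bias condition of profile likelihood theory.

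## 3. Main results.

3.1. *Comparison in finite samples.* Our main theorem is the following.

THEOREM 1. *Under assumption* A, *let* $n\ge1$, $k\ge2$ *and* $\beta>0$, *and put*

$$\kappa=\exp\big\{(2\beta+8)\delta+\sqrt{(1+\beta)/n}\big\},\qquad \rho=(ek)^{1/\beta}.$$

*Then*

$$\mathcal G_{\kappa n}\succeq_{k,\rho}\mathcal P_n\succeq_{k,\rho}\mathcal G_{n/\kappa}.$$

REMARK 1. Take $k=2$. If $\delta\le1$, the choice $\beta=\min(\delta^{-1/2},n^{1/3})$ makes both $\kappa$ and $\rho$ equal to $1+O(\sqrt\delta+n^{-1/3})$. For any $\delta$, the choice $\beta=1$ gives $\kappa\le e^{10\delta+2}$ and $\rho=2e$. The Gaussian experiment depends on the model only through the kernel $\langle u_\theta,u_{\theta'}\rangle$. Up to these factors, that kernel therefore determines the attainable power functions for every null and every alternative.

3.2. *Estimation.* Let $(\mathcal I,\nu)$ be a probability space and $J$ a compact interval. An estimator is a $J$-valued function $S(x)$, jointly measurable in the data and in $x\in\mathcal I$. We call a decision problem *separable* if its loss has the form

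$$\int\ell_\theta(x,S(x))\,d\nu(x),$$

where each $\ell_\theta$ is nonnegative, bounded, measurable, and convex and continuous in its second argument. This includes tests, bounded real functionals under convex loss, and bounded functions under the loss $\int|S-f_\theta|^p\,d\nu$ with $1\le p<\infty$.

THEOREM 2. *Let* $\mathcal E$ *and* $\mathcal E'$ *be dominated experiments with* $\mathcal E'\succeq_{2,\rho}\mathcal E$. *For every estimator* $S$ *in* $\mathcal E$ *there is an estimator* $S'$ *in* $\mathcal E'$ *whose risk is at most* $\rho$ *times that of* $S$, *at every* $\theta$ *and for every separable loss.*

COROLLARY 1. *Under assumption* A, *the minimax risks* $R_n$ *in* $\mathcal P_n$ *and* $R_t^G$ *in* $\mathcal G_t$ *of any separable problem satisfy*

$$\rho^{-1}R^G_{\kappa n}\le R_n\le\rho R^G_{n/\kappa},$$

*with* $\kappa$ *and* $\rho$ *as in Theorem 1 for* $k=2$.

Let $P_0$ be uniform on $[0,1]^d$. Then $\mathcal G_n$ is the white noise model $dY=f\,dx+n^{-1/2}dW$, and the corollary applies to every class of densities $f$ with values in $[e^{-\delta},e^\delta]$.

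REMARK 2. Sharp constants can transfer even when $\delta$ is fixed. Take $2d$ cells with probabilities $(1\pm\gamma\theta_j)/(2d)$, where $\theta\in[-1,1]^d$, $0<\gamma<1$ is fixed and $n\asymp d$. In $\mathcal G_t$ one observes independent $N(M\theta_j,1)$ variables with $M=\gamma\sqrt{t/d}$. For every fixed $M$, the minimax squared error for $d^{-1}\sum_j|\theta_j|$ is asymptotic to $b_*^2(\log\log d/\log d)^2$, where $b_*$ is Bernstein's constant [Cai and Low (2011)]. Letting $d\to\infty$ and then $\beta\to\infty$ in Corollary 1 gives the same asymptotics in the multinomial model, although the expected cell counts are bounded.

The next result removes the reference law. Let $G_t(\delta)$ be the supremum, over $\theta_0\in\Theta$, of the minimax risk in the Gaussian experiment with reference law $P_{\theta_0}$ and parameter set $\{\theta:\|\log(p_\theta/p_{\theta_0})\|_\infty\le\delta\}$.

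THEOREM 3. *Suppose that* $\{\log p_\theta\}$ *is relatively compact in* $L_\infty(\mu)$, *for a finite dominating measure* $\mu$. *For every* $\varepsilon\in(0,1)$ *there are* $\delta,c>0$ *and* $n_0$, *depending only on* $\varepsilon$ *and the model, such that*

$$e^{-\varepsilon}G_{e^{\varepsilon}n}(\delta)\le R_n\le e^{\varepsilon}G_{e^{-\varepsilon}n}(\delta)+e^{-cn}$$

*for all* $n\ge n_0$ *and all separable problems with loss bounded by one.*

By the Arzelà–Ascoli theorem, this covers densities bounded away from zero in a Hölder ball of any positive order.

3.3. *Optimality of exponential average tests.* For tests, the likelihood ratios need not be bounded.

THEOREM 4. *Under assumption* L, *let* $k_n\ge2$ *satisfy* $(\delta_n+n^{-1})\log k_n\to0$. *There is a sequence* $\kappa_n\to1$ *with the following property. Every* $k_n$*-valued statistic in* $\mathcal G_{n/\kappa_n}$ *has a counterpart in* $\mathcal P_n$, *and every such statistic in* $\mathcal P_n$ *has a counterpart in* $\mathcal G_{\kappa_nn}$, *whose law differs from it by* $o(1)$ *in total variation, uniformly in* $\theta$.

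*If* $k_n$ *is bounded and* $\sqrt n\,\delta_n\sup_\theta\|\tilde u_\theta\|\to0$, *one may take* $\kappa_n=1$.

The last condition holds for alternatives at distance $O(n^{-1/2})$. For Hölder densities of order $s$, localized at the rate $n^{-s/(2s+1)}$ up to logarithms, it amounts to the familiar $s>1/2$. Below that threshold, an extra $o(n)$ observations suffice to match all tests.

Now fix $\alpha\in(0,1)$ and any priors $\pi=\pi_n$ for which $\theta\mapsto\tilde u_\theta$ is measurable. Let $\varphi_t$ be the test in $\mathcal G_t$ that has size $\alpha$ at drift zero and rejects for large values of

$$(3)\qquad \int\exp\{\sqrt t\,Y(\Pi\tilde u_\theta)-t\|\Pi\tilde u_\theta\|^2/2\}\,d\pi(\theta).$$

Let $B(t)$ be its average power under $\pi$. For a linear efficient score and a normal prior on its coefficient, (3) is the limiting form of the statistics of Andrews and Ploberger (1994) and Song, Kosorok and Fine (2009).

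COROLLARY 2. *Assume* L *and* N, *and let* $\kappa_n$ *be as in Theorem 4 for* $k_n=2$.

(a) *There are tests in* $\mathcal P_n$ *whose power functions are uniformly within* $o(1)$ *of those of* $\varphi_{n/\kappa_n}$. *They have asymptotic level* $\alpha$ *uniformly over* $\Theta_0$, *and average power* $B(n/\kappa_n)+o(1)$.

(b) *Suppose that* $\pi$ *is least favorable, in the sense that*
$$\int\min\{1,\sqrt n\|\tilde u_\theta-\Pi\tilde u_\theta\|\}\,d\pi(\theta)\to0 .$$
*Then any tests in* $\mathcal P_n$ *of asymptotic level* $\alpha$ *at* $P_0$ *have average power at most* $B(\kappa_nn)+o(1)$.

3.4. *Limits of the approximation.* Neither the dependence on $k$ nor the linear drift is an artifact of the proof.

PROPOSITION 1. (a) *For* $\kappa\ge1$, $0<\gamma\le1/2$ *and* $k=2^m$ *with* $1\le m\le n$, *there is a model with* $|u_\theta|\le\gamma$ *in which* $\mathcal P_n\succeq_{k,\rho}\mathcal G_{n/\kappa}$ *forces* $\rho\ge k^{\gamma/(32\kappa)}$.

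(b) *There is a testing problem on* $[0,1]$ *with* $\sup_\theta\|u_\theta\|_\infty\to0$ *in which no test in* $\mathcal P_n$ *has minimum power exceeding its size by more than* $o(1)$, *but a consistent test exists in the model* $dY=\sqrt{p_\theta}\,dx+(4n)^{-1/2}dW$.

For $n^{-1}\le\delta\le1$, Theorem 1 with $\beta=1/\delta$ gives bounded $\kappa$ and $\rho=(ek)^\delta$. By (a), this exponent has the right order. By (b), the variance-stabilized model of asymptotic equivalence theory cannot replace $\mathcal G_t$.

## 4. Examples.

4.1. *Example 1 revisited: Subgroups in binary and current status regression.* Let $X$ have law $G$, suppose $0<c\le F_0\le1-c$, and put $\sigma^2=F_0(1-F_0)$. Then

$$u_\theta=\frac{(F_\theta-F_0)(D-F_0)}{\sigma^2},\qquad \langle u_\theta,u_{\theta'}\rangle=\int\frac{(F_\theta-F_0)(F_{\theta'}-F_0)}{\sigma^2}\,dG .$$

So $\mathcal G_t$ is the observation of $F_\theta$ in white noise, and $|u_\theta|\le\|F_\theta-F_0\|_\infty/c$.

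In the Cox model with current status data, $F_\theta(v,z)=1-\exp\{-\Lambda(v)e^{r(z)}\}$. Theorem 1 applies with small $\delta$ whenever $\log\Lambda$ and $r$ are uniformly close to their reference values. No differentiability of $\Lambda$ is needed, and $r$ may jump on arbitrary sets.

For a randomized trial, let $X=(Z,A)$, where $A$ is a fair sign independent of $Z$, and let

$$F_\theta=b(Z)+A\tau1\{Z\in\zeta\},\qquad F_0=b_0(Z).$$

We test $\tau=0$ against $\tau=\tau_n\to0$. The subgroup $\zeta$ lies in any class of measurable sets. The baseline $b$ is any measurable function with $\|b-b_0\|_\infty\le\varepsilon_n\to0$.

The drifts due to $b$ and to $\tau$ lie in orthogonal subspaces. The Gaussian maximin power therefore equals the maximin power $M_t$ for detecting the drift $\sqrt t\,\tau_n1_\zeta$ in $L_2(\sigma^{-2}dG)$, with no nuisance parameter. Indeed, fixing $b=b_0$ gives one inequality, and ignoring the first subspace gives the other. By Theorem 4, the maximin power in the trial lies between $M_{n/\kappa_n}-o(1)$ and $M_{\kappa_nn}+o(1)$.

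Gaussian detection bounds, such as those of Addario-Berry et al. (2010) or Abdalla, Paouris and Vershynin (2026), thus apply to the trial with the same leading constants.

4.2. *Example 2 revisited: Homogeneity in normal mixtures.* Let $P_0=N_p(0,I)$, with $p=p_n$ arbitrary, and let

$$P_\theta=\int N_p(\mu,I+C)\,d\theta(\mu,C).$$

Here $\theta$ is any law on vectors $\mu$ and symmetric matrices $C$ with $|\mu|\le a_n/\sqrt{\log n}$ and $\|C\|_F\le a_n/\log n$, where $a_n\to0$. For a single component, a Gaussian integral gives

$$(4)\qquad 1+\|u_{\mu,C}\|^2=\det(I-C^2)^{-1/2}\exp\{\mu'(I-C)^{-1}\mu\}.$$

Put $q=\log n$ and $r=\sqrt{q-1}$. The Ornstein–Uhlenbeck operator with correlation $1/r$ maps $u_{r\mu,r^2C}$ to $u_{\mu,C}$. It is a contraction from $L_2(P_0)$ to $L_q(P_0)$ [Nelson (1973)]. By (4) and Minkowski's inequality, $\|u_\theta\|_{L_q}\le2a_n$ for large $n$. With $\delta_n=2e^2a_n$,

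$$P_0\big[u_\theta^21\{|u_\theta|>\delta_n\}\big]\le\delta_n^2(2a_n/\delta_n)^q=\delta_n^2n^{-2},$$

so (2) holds.

Let $\Theta_0$ consist of the single components with $\epsilon:=|\mu|+\|C\|_F\le\epsilon_n$, where $\epsilon_n=o(n^{-1/4})$. Let $\mathcal H$ be spanned by the Hermite polynomials of degrees one and two. The projection of $u_{\mu,C}$ on $\mathcal H$ has squared norm $|\mu|^2+\|C+\mu\mu'\|_F^2/2$. Expanding (4) shows that this differs from $\|u_{\mu,C}\|^2$ by $O(\epsilon^4)$. Hence N holds.

A mixture with mean zero and covariance $I$ has $u_\theta\perp\mathcal H$, so every prior on such mixtures is least favorable. For normal mixtures, this identifies the least favorable curve sought by Song, Kosorok and Fine (2009): the nuisance parameters move so as to hold the first two moments fixed. By Corollary 2, the optimal power is that of the exponential average (3) of the Hermite coefficients of degree three and higher. This is so in every dimension, whatever the number of components or the rate at which they can be estimated.

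**5. Discussion.** The results do not give equivalence in Le Cam's full sense, which is false at this level of generality. They do not cover nonseparable losses such as the supremum norm. We do not know whether $\sqrt\delta$ in Remark 1 can be improved to $\delta$.

The counterpart $S'$ is obtained by duality. For a Bayes problem one can simply use the Bayes rule for the same prior. For a composite null we prove that optimal tests exist and identify their power, but we give no algorithm. Corollary 2 is also local in the nuisance parameter, whereas Theorem 3 is global. Where their conditions hold, the tests of Song, Kosorok and Fine (2009) have the advantage of being explicit.

## 6. Proofs.

We begin with two lemmas. Fix $\beta>0$ and put $\kappa_0=e^{(2\beta+7)\delta}$. For a probability vector $w$ and a positive vector $z$, write

$$\bar z=\sum_aw_az_a,\qquad \operatorname{Var}_w(z)=\sum_aw_a(z_a-\bar z)^2,\qquad M_w(z)=\Big(\sum_aw_az_a^{-\beta}\Big)^{-1/\beta}.$$

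LEMMA 1. *If* $e^{-\delta}\le z_a\le e^\delta$ *for all* $a$, *then*

$$\kappa_0^{-1}\,\frac{1+\beta}{2}\operatorname{Var}_w(z)\le\bar z-M_w(z)\le\kappa_0\,\frac{1+\beta}{2}\operatorname{Var}_w(z).$$

PROOF. Along any line $z(s)$ in the positive orthant, put $M=M_w(z(s))$, $y_a=\dot z_a/z_a(s)$ and $w^s_a=w_a\{M/z_a(s)\}^\beta$. Then $w^s$ is a probability vector, and differentiation gives

$$(\log M)'=\sum_aw^s_ay_a,\qquad(\log M)''=-\sum_aw^s_ay_a^2-\beta\operatorname{Var}_{w^s}(y).$$

Therefore

$$(5)\qquad M''=-(1+\beta)M\operatorname{Var}_{w^s}(y).$$

Take $z_a(s)=\bar z+s(z_a-\bar z)$ for $0\le s\le1$. Then $M(0)=\bar z$ and $M'(0)=0$, so

$$\bar z-M_w(z)=(1+\beta)\int_0^1(1-s)M\operatorname{Var}_{w^s}(y)\,ds .$$

The numbers $\bar z$, $z_a(s)$ and $M$ all lie in $[e^{-\delta},e^\delta]$. Hence $w^s_a$ is within a factor $e^{2\beta\delta}$ of $w_a$. A variance is a minimal mean squared deviation, so $\operatorname{Var}_{w^s}(y)$ is within the same factor of $\operatorname{Var}_w(y)$. Next,

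$$y_a-y_b=\frac{\bar z\,(z_a-z_b)}{z_a(s)z_b(s)}.$$

Since $\operatorname{Var}_w(y)=\frac12\sum_{a,b}w_aw_b(y_a-y_b)^2$, it is within a factor $e^{6\delta}$ of $\operatorname{Var}_w(z)$. The factor $M$ contributes $e^{\delta}$. Multiplying the three bounds proves the lemma. $\square$

Let $\mathcal Q_\lambda$ be the experiment with $N$ independent observations from $P_\theta$, where $N$ is Poisson with mean $\lambda$. Fix a finite set $F\subset\Theta$ and numbers $c_{a\theta}\ge0$, for $1\le a\le k$ and $\theta\in F$. For an experiment $\mathcal E$ with likelihood ratios $\Lambda_\theta$, define the Bayes value

$$(6)\qquad r(\mathcal E)=\min_S\sum_{a,\theta}c_{a\theta}P_\theta(S=a)=E_0\min_aR_a,\qquad R_a=\sum_{\theta\in F}c_{a\theta}\Lambda_\theta .$$

LEMMA 2. *Under assumption* A, *for every* $t>0$,

$$r(\mathcal Q_{\kappa_0t})\le k^{1/\beta}r(\mathcal G_t),\qquad r(\mathcal G_{\kappa_0t})\le k^{1/\beta}r(\mathcal Q_t).$$

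PROOF. By continuity, we may assume that all $c_{a\theta}>0$. Let $N$ be Poisson with mean $\lambda$, let $X_1,X_2,\dots$ be drawn from $P_0$, and let $(B_t(\theta))_{\theta\in F}$ be a Brownian motion with covariance $t\langle u_\theta,u_{\theta'}\rangle$, all independent. Define $R_a$ as in (6) with

$$\Lambda_\theta=\prod_{i=1}^N\{1+u_\theta(X_i)\}\cdot\exp\{B_t(\theta)-t\|u_\theta\|^2/2\}.$$

These are the likelihood ratios of $\mathcal Q_\lambda$ when $t=0$, and of $\mathcal G_t$ when $\lambda=0$. Put

$$V(R)=\Big(\sum_aR_a^{-\beta}\Big)^{-1/\beta},\qquad H(\lambda,t)=EV(R).$$

Then

$$(7)\qquad k^{-1/\beta}\min_aR_a\le V(R)\le\min_aR_a .$$

Define random weights and functions by

$$w_a=\frac{R_a^{-\beta}}{\sum_bR_b^{-\beta}},\qquad m_a(x)=\frac{1}{R_a}\sum_{\theta\in F}c_{a\theta}\Lambda_\theta u_\theta(x).$$

Each $m_a$ is a convex combination of the $u_\theta$. Thus $P_0m_a=0$ and $e^{-\delta}\le1+m_a\le e^\delta$. Also, for every positive vector $z$,

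$$(8)\qquad V(R_1z_1,\dots,R_kz_k)=V(R)M_w(z).$$

We compute the two partial derivatives of $H$. An additional observation $x$ multiplies $R_a$ by $1+m_a(x)$. Differentiating the Poisson weights, and using (8) and $P_0m_a=0$, gives

$$(9)\qquad -\partial_\lambda H=E\Big[V(R)\int\Big\{\sum_aw_a(1+m_a(x))-M_w(1+m(x))\Big\}\,dP_0(x)\Big].$$

Given the Poisson sample, the $R_a$ are positive continuous martingales in $t$, with quadratic covariations $R_aR_b\langle m_a,m_b\rangle\,dt$. By (8), and by (5) at $z=(1,\dots,1)$,

$$\sum_{a,b}\partial_a\partial_bV(R)\,R_aR_b\,y_ay_b=-(1+\beta)V(R)\operatorname{Var}_w(y)$$

for every vector $y$. Itô's formula therefore gives

$$(10)\qquad -\partial_tH=E\Big[V(R)\int\frac{1+\beta}{2}\operatorname{Var}_w(m(x))\,dP_0(x)\Big].$$

To justify these steps, note that the integrands are bounded by a constant times $V(R)\le R_1$. The second moment of $R_1$ is locally bounded in $(\lambda,t)$. The stochastic integral in Itô's formula has quadratic variation $V(R)^2\|\sum_aw_am_a\|^2dt$, so it is a martingale. Dominated convergence shows that (9) and (10) are continuous in $(\lambda,t)$.

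Apply Lemma 1 to $z=1+m(x)$ inside the expectations. This yields

$$\kappa_0^{-1}(-\partial_tH)\le-\partial_\lambda H\le\kappa_0(-\partial_tH).$$

By the first inequality, $s\mapsto H(s\kappa_0t,(1-s)t)$ is nonincreasing on $[0,1]$. By the second, so is $s\mapsto H((1-s)t,s\kappa_0t)$. Hence

$$H(\kappa_0t,0)\le H(0,t),\qquad H(0,\kappa_0t)\le H(t,0).$$

The lemma now follows from (7). $\square$

PROOF OF THEOREM 1. We first pass from Bayes values to (1). Let $(\mathcal E',\mathcal E)$ be either $(\mathcal Q_{\kappa_0t},\mathcal G_t)$ or $(\mathcal G_{\kappa_0t},\mathcal Q_t)$, and put $\rho_0=k^{1/\beta}$. Fix $S$ in $\mathcal E$ and let $q_{a\theta}=P_\theta(S=a)$.

A randomized statistic in $\mathcal E'$ is a measurable map into the probability simplex. These maps form a convex, weak-$*$ compact subset of $L_\infty^k$ of the reference law. Each probability $P'_\theta(S'=a)$ is a continuous linear function on this set.

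For finite $F$, the attainable arrays $\{P'_\theta(S'=a):a\le k,\ \theta\in F\}$ thus form a compact convex set $\mathcal C$. Suppose that $\mathcal C$ does not meet $\{x:x\le\rho_0q\}$. Strict separation then gives an array $c$, necessarily nonnegative, with

$$r(\mathcal E')=\min_{x\in\mathcal C}\sum c_{a\theta}x_{a\theta}>\rho_0\sum c_{a\theta}q_{a\theta}\ge\rho_0\,r(\mathcal E).$$

This contradicts Lemma 2. So (1) can be met on every finite $F$, and by compactness on all of $\Theta$. We have shown that

$$(11)\qquad \mathcal Q_{\kappa_0t}\succeq_{k,\rho_0}\mathcal G_t,\qquad\mathcal G_{\kappa_0t}\succeq_{k,\rho_0}\mathcal Q_t .$$

It remains to fix the sample size. Put $s=\delta+\sqrt{(1+\beta)/n}$, so that $\kappa=\kappa_0e^s$.

Let $\lambda=ne^{-s}$. Given $n$ observations, draw $N$ from the Poisson law with mean $\lambda$ conditioned on $N\le n$, and keep the first $N$ observations. For the unconditioned law, Chebyshev's inequality gives

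$$P(N>n)\le\frac{\lambda}{(n-\lambda)^2}=\frac1{4n\sinh^2(s/2)}\le\frac1{ns^2}\le\frac1{1+\beta}.$$

The resulting sample therefore has law at most $1+1/\beta$ times its law in $\mathcal Q_\lambda$. Hence $\mathcal P_n\succeq_{k,1+1/\beta}\mathcal Q_{ne^{-s}}$.

Now let $\lambda=ne^s$. Given the Poisson sample, keep $\min(N,n)$ observations and complete them to $n$ with draws from $P_0$. Since $P_0\le e^\delta P_\theta$, the resulting law is at most $Ee^{\delta(n-N)_+}$ times $P_\theta^n$. Because $s\ge\delta$,

$$Ee^{\delta(n-N)_+}\le1+Ee^{s(n-N)}=1+e^{-n(e^s-1-s)}\le1+e^{-(1+\beta)/2}\le1+1/\beta .$$

Hence $\mathcal Q_{ne^s}\succeq_{k,1+1/\beta}\mathcal P_n$. Composing these two relations with (11), and using $1+1/\beta\le e^{1/\beta}$, completes the proof. $\square$

PROOF OF THEOREM 2. By Jensen's inequality, we may assume that $S$ is not randomized. Write $J=[s_-,s_+]$.

Suppose first that $S$ does not depend on $x$ and takes finitely many values. There are only finitely many distinct events $\{S\ge t\}$, and we match each by a test function $\phi_t\in[0,1]$ in $\mathcal E'$. Thus, for all $\theta$ and $t\in J$,

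$$E'_\theta\phi_t\le\rho P_\theta(S\ge t),\qquad E'_\theta(1-\phi_t)\le\rho P_\theta(S<t).$$

Put $S'=s_-+\int_J\phi_t\,dt$. For $c\in J$,

$$(S'-c)_+\le\int_c^{s_+}\phi_t\,dt,\qquad(c-S')_+\le\int_{s_-}^c(1-\phi_t)\,dt .$$

Taking expectations gives $E'_\theta\ell(S')\le\rho E_\theta\ell(S)$ for $\ell(s)=(s-c)_+$ and for $\ell(s)=(c-s)_+$. The inequality also holds for nonnegative constants. Every nonnegative continuous convex function on $J$ is a uniform limit of nonnegative combinations of these functions, as one sees by expanding a piecewise linear interpolant about its minimum. So the inequality holds for all such $\ell$.

Next, let $S(x)=\sum_iS_i1_{A_i}(x)$, for a finite partition $(A_i)$ of $\mathcal I$ and finitely valued $S_i$. Apply the first step to each $S_i$, with $\ell(s)=\int_{A_i}\ell_\theta(x,s)\,d\nu(x)$.

Finally, let $P$ and $P'$ be dominating probabilities. A general $S$ is a limit in $L_2(P\otimes\nu)$ of estimators $S_j$ of the preceding form. A subsequence of their counterparts $S'_j$ converges weakly in $L_2(P'\otimes\nu)$ to a $J$-valued function $S'$. For each $\theta$ and each loss, the risk is convex and strongly continuous on $J$-valued functions, and hence weakly lower semicontinuous. Passing to the limit proves the claim. $\square$

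PROOF OF COROLLARY 1. Apply Theorem 2 to the two relations in Theorem 1. $\square$

PROOF OF THEOREM 3. Choose $\beta$ with $(2e)^{1/\beta}\le e^\varepsilon$, and then $\delta$ with $(2\beta+8)\delta\le\varepsilon/4$. The lower bound follows, for large $n$, by restricting the parameter set to each neighborhood and applying Corollary 1.

For the upper bound, note that $g\mapsto e^g$ is a continuous injection of the compact closure of $\{\log p_\theta\}$ into $L_1(\mu)$. Its inverse is uniformly continuous. So there is a $\gamma>0$ such that $\|p_\theta-p_{\theta'}\|_1\le\gamma$ implies $\|\log(p_\theta/p_{\theta'})\|_\infty\le\delta$.

Take a $\gamma/8$-net $p_1,\dots,p_K$ of the model in $L_1$, consisting of members of the model. We use the minimum distance estimator [Devroye and Lugosi (2001), Chapter 6]. Let $\mathbb P_m$ be the empirical law of the first $m=\lceil\varepsilon n/8\rceil$ observations. Choose $\hat\jmath$ to minimize $\max_A|P_j(A)-\mathbb P_m(A)|$, where $A$ ranges over the sets $\{p_i>p_l\}$.

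Put $\Delta=\max_A|P_\theta(A)-\mathbb P_m(A)|$, and let $p_j$ be the net point nearest to $p_\theta$. Then

$$\|p_{\hat\jmath}-p_j\|_1\le4\max_A|P_j(A)-\mathbb P_m(A)|\le\gamma/4+4\Delta .$$

By Hoeffding's inequality, $\|p_{\hat\jmath}-p_\theta\|_1\le\gamma$ except with probability at most $2K^2e^{-m\gamma^2/32}$.

Apply to the remaining observations a rule that is minimax, to within $e^{-n}$, on the $\delta$-neighborhood of $p_{\hat\jmath}$. For large $n$ we have $n-m\ge e^{-\varepsilon/2}n$, and the factor $\kappa$ for this sample size is at most $e^{\varepsilon/2}$. Corollary 1 now gives the upper bound. $\square$

PROOF OF THEOREM 4. Let $\gamma_n\to0$ be the supremum in L, and assume $\delta_n\le1/4$. Then $|\tilde u_\theta|\le2\delta_n$, so the laws $\tilde P_\theta=(1+\tilde u_\theta)P_0$ satisfy A with $\delta=4\delta_n$. We compare them with $P_\theta$.

Put $c=P_0v_\theta=-\int_{E_\theta}(p_\theta-p_0)$, so that $|c|\le\delta_n$. On $E_\theta$,

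$$\frac{|p_\theta-p_0|}{(\sqrt{p_\theta}-\sqrt{p_0})^2}\le\frac{2(p_\theta+p_0)}{|p_\theta-p_0|}\le2+\frac4{\delta_n}\le\frac5{\delta_n}.$$

Hence $|c|\le5\gamma_n/(n\delta_n)$, and therefore $c^2\le5\gamma_n/n$.

Let $p^\circ=p_\theta1_{E_\theta^c}+p_01_{E_\theta}$. Then $p^\circ\ge3p_0/4$ and $\tilde p_\theta=p^\circ-cp_0$, so

$$\int(\sqrt{p_\theta}-\sqrt{p^\circ})^2\le\gamma_n/n,\qquad\int(\sqrt{p^\circ}-\sqrt{\tilde p_\theta})^2\le4c^2/3\le7\gamma_n/n .$$

Squared Hellinger distance is subadditive over products. It follows that $P_\theta^n$ and $\tilde P_\theta^n$ are within $4\sqrt{\gamma_n}$ in total variation.

Apply Theorem 1 to $(\tilde P_\theta)$ with $\beta_n=\{\log(ek_n)/(\delta_n+n^{-1})\}^{1/2}$. Then $\kappa\to1$ and $\rho\to1$, which proves the first assertion.

For the second, put $r_n=\sqrt n\sup_\theta\|\tilde u_\theta\|$. We have $r_n\delta_n\to0$ and $r_n/\sqrt n\le2\delta_n\to0$. Choose $\beta_n\to\infty$ so slowly that $\beta_n(1+r_n)(\delta_n+n^{-1/2})\to0$. Then $\rho\to1$ and $(\kappa-1)r_n\to0$. The drifts in $\mathcal G_{n/\kappa}$, $\mathcal G_n$ and $\mathcal G_{\kappa n}$ therefore differ by $o(1)$ uniformly in $\theta$, and so do the laws. $\square$

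PROOF OF COROLLARY 2. The power of $\varphi_t$ at $\theta$ is a 1-Lipschitz function of $\sqrt t\,\Pi\tilde u_\theta$, equal to $\alpha$ at zero. Part (a) follows from N and Theorem 4.

For (b), Theorem 4 gives a test in $\mathcal G_{\kappa_nn}$ whose power function is uniformly within $o(1)$ of that of the given test. After multiplication by a factor $1-o(1)$, it has size at most $\alpha$ at drift zero. Replacing $\tilde u_\theta$ by $\Pi\tilde u_\theta$ changes its average power by $o(1)$. The likelihood ratio of the resulting mixture is (3), so the Neyman–Pearson lemma bounds the average power by $B(\kappa_nn)+o(1)$. $\square$

PROOF OF PROPOSITION 1. For (a), put $\omega=1/(64\kappa)$. Let $P_0$ give mass $\omega/(2n)$ to each point $(j,y)$, where $1\le j\le m$ and $y=\pm1$, and put the remaining mass at a point $0$. For $\theta\in\{\pm1\}^m$, set $u_\theta(j,y)=\gamma\theta_jy$ and $u_\theta(0)=0$.

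In $\mathcal G_{n/\kappa}$ one observes independent $N(x\theta_j,1)$ variables, with $x=\gamma/(8\kappa)$. Their vector of signs $S$ satisfies

$$P_\theta(S=-\theta)=\Phi(-x)^m\le2^{-m}e^{-mx/2},$$

since $2\Phi(-x)\le1-x/2$ on $[0,1]$. For any $S'$ in $\mathcal P_n$, the average of $P_\theta(S'=-\theta)$ over $\theta$ is at least

$$2^{-m}E_0\min_\theta\prod_{i=1}^n\{1+u_\theta(X_i)\}\ge2^{-m}(1-m\omega\gamma/n)^n\ge2^{-m}e^{-2m\omega\gamma}.$$

Thus (1) forces $\rho\ge e^{m\gamma/(32\kappa)}\ge k^{\gamma/(32\kappa)}$.

For (b), let the null $P_0$ be uniform. Put $\gamma=n^{-1/5}$ and divide $[0,1]$ into $d=n^2$ equal intervals. For $\theta\in\{\pm1\}^d$, let $u_\theta$ equal $\gamma\theta_j$ on the left half of the $j$th interval and $-\gamma\theta_j$ on its right half. Under the uniform prior, the likelihood ratio in $\mathcal P_n$ has second moment

$$E\Big(1+\frac{\gamma^2}{d}\sum_j\theta_j\theta'_j\Big)^n\le\exp\Big(\frac{n^2\gamma^4}{2d}\Big)\to1,$$

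where $\theta$ and $\theta'$ are independent draws from the prior. So no test has average power exceeding its size by more than $o(1)$.

In the square root model, $\int dY$ has standard deviation $(4n)^{-1/2}$. Its mean is $1$ under the null and at most $1-\gamma^2/8$ under every alternative. Since $\sqrt n\,\gamma^2\to\infty$, it gives a consistent test. $\square$
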